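\documentclass[a4paper]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{enumerate}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\s}{s}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\relint}{relint}
\DeclareMathOperator{\inter}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Face numbers of centrally symmetric polytopes counted with flags]{Face numbers of centrally symmetric polytopes counted with flags}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
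Give each face $F$ of a polytope the weight $\mu(F)$ obtained by dividing its number of complete flags by that of a simplex of the same dimension. We prove that every centrally symmetric $d$-polytope $Q$ satisfies $\sum_{F\ne Q}\mu(F)\,t^{\dim F+1}\ge(1+2t)^d$ for all $t>0$, with equality only for crosspolytopes. For $t=1$ this is Kalai's $3^d$-conjecture with the faces counted by weight, and for $t\to\infty$ it is Kalai's flag conjecture. The unweighted $3^d$-conjecture is not settled here, but it follows up to a factor equal to the largest weight of a proper face.
\end{abstract}

\maketitle

\section{Introduction}

Let $Q$ be a $d$-dimensional convex polytope that is \emph{centrally symmetric}, that is, $Q=-Q$. Write $\s(Q)$ for its number of nonempty faces and $\Phi(Q)$ for its number of complete flags. Two conjectures of Kalai say that the crosspolytope minimizes both numbers. The first was posed in \cite{kalai}; for the second see \cite{fvw}.

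\begin{conjecture*}[$3^d$-conjecture]
$\s(Q)\ge 3^d$.
\end{conjecture*}

\begin{conjecture*}[Flag conjecture]
$\Phi(Q)\ge 2^d\,d!$.
\end{conjecture*}

The $3^d$-conjecture holds for simplicial and for simple polytopes by Stanley \cite{stanley}, and for $d\le4$ by Sanyal, Werner \& Ziegler \cite{swz}. Freij, Henze, Schmitt \& Ziegler \cite{fhsz} proved it for the Hansen polytopes of split graphs. It is also known for unconditional and locally anti-blocking polytopes \cite{cp,sw}. The flag conjecture was first proved for the last two classes \cite{fvw,chor}. In 2026 Winter \cite{winter} deduced it from the symmetric Mahler inequality, of which OpenAI \cite{openai} has given a proof.

Our main result is a sharp inequality for all centrally symmetric polytopes that connects the two conjectures. Put $\mu(F)=\Phi(F)/(\dim F+1)!$, so that simplices have weight~$1$. Then
\begin{equation}\label{eq:main}
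\sum_{F\ne Q}\mu(F)\,t^{\dim F+1}\ \ge\ (1+2t)^d\qquad\text{for all }t>0,
\end{equation}
where the sum includes the empty face. Equality holds only for crosspolytopes. The leading coefficients in \eqref{eq:main} give the flag conjecture. At $t=1$ we find that the faces of $Q$ have total weight at least $3^d$. For simplicial polytopes this is the bound $\s(Q)\ge3^d$ that follows from Stanley's theorem.

We do not prove the $3^d$-conjecture itself, because faces that are not simplices have weight greater than one. The closest earlier weighted count we know comes from A'Campo-Neuen's theorem on toric $h$-vectors \cite{acampo}. It gives $\sum_{F\ne Q} g(F,2)\ge3^d$, where $g$ is the toric $g$-polynomial. That count gives an $n$-gon the weight $2n-5$, whereas ours gives it the weight $n/3$.

The proof builds on the method of \cite{openai}. There a mass estimate for holomorphic maps is applied to a planar domain of Gross \cite{gross} that represents the uniform distribution on an interval. We replace the uniform distribution by a mixture of two others. One is the arcsine law. Under it each face has volume at most one, however complicated it is, by a formula from pluripotential theory \cite{blmr}. The other is a logarithmic law concentrated near the facets. It counts chains of faces, much as the volume of large Funk balls counts flags in \cite{fvw}. The new step is to show that the mixture splits into one contribution for each face, with the arcsine law acting along the face and the logarithmic law across it. Neither Mahler's inequality nor Winter's is used.

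Section 2 introduces the flag weight and the arcsine volume of a face. Section 3 proves a volume bound for general densities. In Section 4 we apply it to the mixture, prove \eqref{eq:main}, and derive lower bounds on $\s(Q)$.

\smallskip

\emph{General assumptions.} Throughout, $d\ge1$ and
\[
P=\{x\in\rr^d: |b_ix|\le1\text{ for }i=1,\dots,N\}
\]
is a centrally symmetric polytope, with one row vector $b_i$ for each pair of opposite facets. The polytope $Q$ in \eqref{eq:main} will be its polar $P^\ast$. A \emph{basis} is a set $I$ of $d$ indices for which the matrix $b_I$ with rows $b_i$, $i\in I$, is invertible. The open unit disk in $\cc$ is $\dd$. Our reference for polytopes is \cite{ziegler}.

\section{Flag Weights and Arcsine Volumes}

We attach two numbers to a face. The first is combinatorial.

\begin{definition}[Flag weight]
A \emph{complete flag} of an $n$-polytope $F$ is a chain of faces $F_0\subset\dots\subset F_n=F$ with $\dim F_k=k$. Their number is $\Phi(F)$. The \emph{flag weight} of $F$ is $\mu(F)=\Phi(F)/(n+1)!$. We set $\mu(\emptyset)=1$ and $\dim\emptyset=-1$.
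\end{definition}

Let $F$ be a nonempty face of $P$ of codimension $r$. A \emph{chain down to $F$} is a sequence of faces
\[
P=G_0\supset G_1\supset\dots\supset G_r=F,\qquad \dim G_k=d-k.
\]
The dual face $F^\diamond$ of $P^\ast$ has dimension $r-1$, and its complete flags correspond to the chains down to $F$. So there are exactly $r!\,\mu(F^\diamond)$ such chains.

The second number depends on how $F$ sits in $P$. Let
\[
\sigma(u)=\frac1{\pi\sqrt{1-u^2}},\qquad -1<u<1,
\]
be the arcsine density. Let $A(F)$ be the set of indices $i$ with $|b_ix|<1$ on $\relint F$. For every other index, $b_ix$ is constantly $1$ or constantly $-1$ on $F$.

\begin{definition}[Arcsine volume]
Let $F$ be a face of $P$ of dimension $n\ge1$, and let $b_i|_F$ be the restriction of $b_i$ to the direction space of $F$. For $x\in\relint F$ put
\[
K_F(x)=\conv\{\pm\sigma(b_ix)\,b_i|_F: i\in A(F)\}.
\]
The \emph{arcsine volume} of $F$ is
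\[
\alpha(F)=\frac{n!}{2^n}\int_{\relint F}\vol_n K_F(x)\,dx .
\]
For a vertex $F$ we set $\alpha(F)=1$.
\end{definition}

Since $K_F(x)$ consists of covectors, the measure $\vol_nK_F(x)\,dx$ does not depend on the coordinates chosen on $F$.

\begin{lemma}\label{lem:alpha}
The arcsine volumes have the following properties.
\begin{enumerate}[\rm(i)]
\item $\alpha(F)\le1$ for every nonempty face $F$ of $P$.
\item If $\alpha(F)=1$ for all faces of dimension one and two, then $P$ is a linear image of a cube.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) View $F$ as a convex body in $\rr^n\subset\cc^n$. Its extremal function $V_F$ is the supremum of all plurisubharmonic functions $v$ on $\cc^n$ with $v\le0$ on $F$ and $v(z)\le\log^+|z|+O(1)$. We use the following theorem of Burns, Levenberg, Ma'u \& R\'ev\'esz \cite[Theorem 1.1]{blmr}, together with the fact that the Monge--Amp\`ere measure of $V_F$ has total mass $(2\pi)^n$. For $x\in\inter F$ the limit
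\[
\delta(x,y)=\lim_{h\downarrow0}V_F(x+ihy)/h
\]
exists and is a norm in $y\in\rr^n$. If $B_x$ is the unit ball of the dual norm, then
\[
n!\int_{\inter F}\vol_n B_x\,dx=(2\pi)^n .
\]

For $j\in A(F)$ let $\ell(x)=b_jx$, an affine function from $F$ to $[-1,1]$. Then $\log|\ell+\sqrt{\ell^2-1}|$, with the branch that makes it nonnegative, is one of the functions $v$. Differentiating it gives $\delta(x,y)\ge|b_jy|/\sqrt{1-(b_jx)^2}$. Hence $\pi K_F(x)\subseteq B_x$, and $\alpha(F)\le1$ follows.

(ii) Let $F$ be an edge, parametrized by $u\in[-1,1]$. For $i\in A(F)$ write $b_ix=p_i+q_iu$, where $|p_i|+|q_i|\le1$ and $|p_i|<1$. Then
\[
1-(p_i+q_iu)^2\ge q_i^2(1-u^2),
\]
and at $u=0$ this is strict unless $|q_i|=1$. Since $\alpha(F)=\int_{-1}^1\max_i|q_i|\,\sigma(p_i+q_iu)\,du$, the value $1$ forces $|q_i|=1$ for some $i$. Thus
\begin{equation}\label{eq:edge}
\text{every edge of $P$ joins two opposite facets of $P$.}
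\end{equation}

Now let $F$ be a two-dimensional face with $m$ edges. By \eqref{eq:edge} the endpoints of each edge lie on two distinct parallel supporting lines of $F$. So the exterior angles at these endpoints add up to at least $\pi$. Summing over the edges gives $4\pi\ge m\pi$. If $m=4$, all these inequalities are equalities and $F$ is a parallelogram.

Suppose that $m=3$, and let $\lambda_1,\lambda_2,\lambda_3$ be barycentric coordinates on $F$. For $i\in A(F)$ write $(1+b_ix)/2=p=\sum_k a_k\lambda_k$ with $a_k\in[0,1]$. Using $\sum_k d\lambda_k=0$ and the Cauchy--Schwarz inequality, we get
\[
(dp)^2=\Big(\sum_k(a_k-p)\,d\lambda_k\Big)^2\le p(1-p)\,g,\qquad\text{where } g=\sum_k\frac{(d\lambda_k)^2}{\lambda_k}.
\]
Hence $\pi K_F(x)$ lies in the dual unit ball of the Riemannian metric $g$. A polygon inside an ellipse has strictly smaller area. The map $(2\sqrt{\lambda_k})_k$ identifies $(F,g)$ with an octant of the sphere of radius $2$, which has area $2\pi$. Therefore
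\[
\alpha(F)<\frac12\cdot\frac1{\pi^2}\cdot\pi\cdot2\pi=1,
\]
contrary to the assumption.

All two-dimensional faces are thus centrally symmetric, so $P$ is a zonotope \cite[Section 7.3]{ziegler}. Write $P=\sum_k[-g_k,g_k]$ with pairwise nonparallel $g_k$. Each $2g_k$ is an edge vector, so by \eqref{eq:edge} there is an $i$ with $|b_ig_k|=1$. On the other hand $\sum_l|b_ig_l|=\max_{x\in P}b_ix=1$. Hence $b_ig_l=0$ for $l\ne k$, and the $g_k$ are linearly independent.
\end{proof}

\section{Volumes Attached to a Density}

We now replace the arcsine density by a general one, and consider only the face $P$ itself. In the Mahler inequality the density is constant.

\begin{definition}
A density is \emph{admissible} if it is an even continuous probability density $\rho$ on $(-1,1)$ with $\inf\rho>0$. For such a density put
\[
K_\rho(x)=\conv\{\pm\rho(b_ix)\,b_i:1\le i\le N\},\qquad
V(P,\rho)=\frac{d!}{2^d}\int_{\inter P}\vol K_\rho(x)\,dx .
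\]
\end{definition}

We will often use the following estimate. For numbers $c_i\ge0$,
\begin{equation}\label{eq:major}
\frac{d!}{2^d}\vol\conv\{\pm c_ib_i:1\le i\le N\}\ \le\ \sum_{I\text{ basis}}|\det b_I|\prod_{i\in I}c_i .
\end{equation}
Indeed, if the convex hull is full-dimensional, then by Carath\'eodory's theorem it is covered by the crosspolytopes $\conv\{\pm c_ib_i:i\in I\}$.

The first lemma is Gross's conformal Skorokhod embedding \cite{gross}. We include a proof because we need its level curves.

\begin{lemma}\label{lem:gross}
Let $\rho$ be admissible. There is an injective holomorphic map $\psi:\dd\to\cc$ with $\psi(0)=0$ that has the following properties. For each $0<r<1$ there are a number $m_r\in(0,1)$ and functions $\lambda_r,\rho_r$, positive on $(-m_r,m_r)$ and zero elsewhere, such that:
\begin{enumerate}[\rm(i)]
\item $\psi(r\overline\dd)=\{u+iv:|u|\le m_r,\ |v|\le\lambda_r(u)\}$.
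\item If $\theta$ is a uniform random angle, then $\psi(re^{i\theta})$ is distributed as $U+i\ve\lambda_r(U)$, where $U$ has density $\rho_r$ and $\ve$ is an independent uniform sign.
\item $\rho_r\to\rho$ pointwise on $(-1,1)$ as $r\to1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $q$ on $[0,\pi]$ by $\int_{q(\theta)}^1\rho=\theta/\pi$, and extend it to an even $2\pi$-periodic function. On $(0,\pi)$ the derivative $q'=-1/(\pi\rho\circ q)$ is negative, bounded and continuous. Also $q(\pi-\theta)=-q(\theta)$, so $q$ has mean zero. Let $\sum_{k\ge1}a_k\cos k\theta$ be its Fourier series, and put
\[
\psi(w)=\sum_{k\ge1}a_kw^k,\qquad \psi(re^{i\theta})=q_r(\theta)+iy_r(\theta).
\]
Then $q_r$ is the Poisson integral of $q$, and $q_r'$ is that of the odd function $q'$. For $\theta,\varphi\in(0,\pi)$ the Poisson kernel is larger at $\theta-\varphi$ than at $\theta+\varphi$. Hence $q_r'<0$ on $(0,\pi)$. The Cauchy--Riemann equation $r\,\partial_ry_r=-q_r'$ and $y_0=0$ now give $y_r>0$ on $(0,\pi)$.

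So $\psi$ maps the circle of radius $r$ injectively onto the union of the graphs of $\pm\lambda_r$ over $[-m_r,m_r]$, where $m_r=q_r(0)$ and $\lambda_r(q_r(\theta))=y_r(\theta)$ for $0\le\theta\le\pi$. By the argument principle $\psi$ maps $r\dd$ bijectively onto the inside of this curve. This proves injectivity and (i). It also proves (ii), with $\rho_r(q_r(\theta))=1/(\pi|q_r'(\theta)|)$. Finally $q_r\to q$ uniformly, and $q_r'\to q'$ locally uniformly on $(0,\pi)$. This gives (iii).
\end{proof}

The analytic input is the following estimate. It is a special case of the theory of generalized Lelong numbers \cite[Sections 3 and 5]{demailly}, and a direct proof in this normalization is in \cite[Section 4]{openai}. Let $\Omega\subseteq\cc^d$ be an open set containing $0$, and let $f:\Omega\to\cc^N$ be holomorphic with $f^{-1}(0)=\{0\}$. Suppose that $f(z)=H(z)+O(|z|^{k+1})$ near $0$, where $H$ is a homogeneous polynomial map of degree $k\ge1$ that vanishes only at $0$. Suppose also that $\{|f|\le s\}$ is compact for all $s<1$. Then
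\begin{equation}\label{eq:mass}
\int_{\{|f|<1\}}\ \sum_{|I|=d}\Big|\det\Big(\frac{\partial f_i}{\partial z_j}\Big)_{i\in I,\ j\le d}\Big|^2\,dV\ \ge\ \frac{(\pi k)^d}{d!}.
\end{equation}

The next lemma and its proof are those of \cite[Section 5]{openai}, except that we allow a different map for each row.

\begin{lemma}\label{lem:feasible}
Let $\psi_1,\dots,\psi_N$ be injective and holomorphic near $\overline\dd$, with $\psi_j(0)=0$, and put $D_j=\psi_j(\dd)$. For a basis $I$ choose independent uniform angles $\theta_j$, $j\in I$, and define $Z_I\in\cc^d$ by $b_jZ_I=\psi_j(e^{i\theta_j})$ for $j\in I$. Let $p_I$ be the probability that $b_jZ_I\in\overline{D_j}$ for all $j$. Then $\sum_Ip_I\ge1$.
\end{lemma}

\begin{proof}
Let $\Omega=\{z:b_jz\in D_j\text{ for all }j\}$ and $w_j=\psi_j^{-1}(b_jz)$. Since the rows $b_j$ span, \eqref{eq:mass} applies to $f=(w_1^k,\dots,w_N^k)$. Only bases contribute to the sum.

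For a basis $I$ use $(w_j)_{j\in I}$ as coordinates, and write $w_j=s_j^{1/(2k)}e^{i\theta_j}$. The area form $k^2|w_j|^{2k-2}dA(w_j)$ becomes $\frac k2\,ds_j\,d\theta_j$. On $\{|f|<1\}$ the vector $s$ lies in the simplex $\Delta=\{s\ge0:\sum s_j<1\}$. So the term of $I$ in \eqref{eq:mass} is at most
\[
(\pi k)^d\int_\Delta\pp_\theta\Big(b_I^{-1}\big(\psi_j(s_j^{1/(2k)}e^{i\theta_j})\big)_{j\in I}\in\Omega\Big)\,ds .
\]
As $k\to\infty$, the point inside the probability tends to $Z_I$ whenever all $s_j>0$. By Fatou's lemma the upper limit of the integral is at most $p_I\vol\Delta=p_I/d!$. Divide \eqref{eq:mass} by $(\pi k)^d$ and let $k\to\infty$.
\end{proof}

\begin{theorem}\label{thm:density}
$V(P,\rho)\ge1$ for every admissible density $\rho$.
\end{theorem}

\begin{proof}
Take $\psi$ from Lemma \ref{lem:gross}, choose radii $r_1,\dots,r_N\in(0,1)$, and apply Lemma~\ref{lem:feasible} to $\psi_j(w)=\psi(r_jw)$. We abbreviate $m_{r_j},\lambda_{r_j},\rho_{r_j}$ by $m_j,\lambda_j,\rho_j$.

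If $j\notin I$, then $Z_I$ does not depend on $r_j$, and $b_jZ_I\in\partial D_j$ holds for at most one value of $r_j$. By Fubini's theorem, almost every choice of the radii satisfies
\begin{equation}\label{eq:ties}
\pp(b_jZ_I\in\partial D_j)=0\qquad\text{for all bases $I$ and all $j\notin I$.}
\end{equation}
Fix such a choice. Put $P'=\{x:|b_jx|<m_j\text{ for all }j\}$, a subset of $\inter P$. For $x\in P'$ consider the polytope
\[
Y_x=\{y\in\rr^d:|b_jy|\le\lambda_j(b_jx)\text{ for all }j\}.
\]
For a basis $I$ and signs $\ve\in\{\pm1\}^I$, call $(I,\ve)$ \emph{feasible at $x$} if the solution $y$ of $b_jy=\ve_j\lambda_j(b_jx)$, $j\in I$, lies in $Y_x$. By Lemma \ref{lem:gross}(ii) the real part of $Z_I$ has density $|\det b_I|\prod_{j\in I}\rho_j(b_jx)$. Together with Lemma \ref{lem:gross}(i) this gives
\begin{equation}\label{eq:sum}
1\le\sum_Ip_I=2^{-d}\int_{P'}\ \sum_{(I,\ve)\text{ feasible at }x}|\det b_I|\prod_{j\in I}\rho_j(b_jx)\,dx .
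\end{equation}

These densities are positive on $P'$. So by \eqref{eq:ties}, for almost every $x\in P'$, each feasible pair defines a vertex of $Y_x$ at which no further constraint is tight. Different pairs then define different vertices. Their normal cones, spanned by the vectors $\ve_jb_j$ with $j\in I$, have disjoint interiors. Hence so do the simplices
\[
\conv\big(\{0\}\cup\{\ve_j\rho_j(b_jx)\,b_j:j\in I\}\big).
\]
The summands in \eqref{eq:sum} are $d!$ times the volumes of these simplices. It follows that
\begin{equation}\label{eq:approx}
1\le\frac{d!}{2^d}\int_{\inter P}\vol\conv\{\pm\rho_j(b_jx)\,b_j:1\le j\le N\}\,dx .
\end{equation}

Now let all radii tend to $1$ through choices that satisfy \eqref{eq:ties}. The integrand converges pointwise to $\vol K_\rho(x)$. By \eqref{eq:major} it is bounded by a multiple of $\sum_I|\det b_I|\prod_{j\in I}\rho_j(b_jx)$. Each term of this sum is a probability density on $\rr^d$ that converges almost everywhere to a probability density, and hence converges in $L^1$ by Scheff\'e's lemma. The integrands in \eqref{eq:approx} are therefore uniformly integrable, and we may pass to the limit.
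\end{proof}

\section{Weighted Face Numbers}

We will prove the main result, Theorem \ref{thm:main}, by evaluating $V(P,\rho)$ for densities that concentrate part of their mass near $\pm1$. For this we need coordinates adapted to a chain of faces.

\subsection{Coordinates along a chain.}\label{sec:coord}

The \emph{slacks} of $P$ are the $2N$ affine functions $1\pm b_ix$. Let $C=(G_0,\dots,G_r)$ be a chain down to $F$. For $k=1,\dots,r$ fix a slack $\ell_k$ that vanishes on $G_k$ but not on $G_{k-1}$. These slacks have independent linear parts, and
\[
\aff G_k=\{\ell_1=\dots=\ell_k=0\}.
\]
Fix vectors $v_1,\dots,v_r$ with $d\ell_j(v_k)=\delta_{jk}$. Every point of $\rr^d$ can be written uniquely as $\xi+\sum_k\ell_k(x)v_k$ with $\xi\in\aff F$.

\begin{lemma}\label{lem:slack}
Let $\ell$ be a slack that vanishes on $F$, and let $k$ be the least index such that $\ell$ vanishes on $G_k$. Then $\ell=c_1\ell_1+\dots+c_k\ell_k$ with $c_k>0$.
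\end{lemma}

\begin{proof}
Since $\ell$ vanishes on $\aff G_k$, it is a linear combination of $\ell_1,\dots,\ell_k$. On $G_{k-1}$ we have $\ell=c_k\ell_k$, and both slacks are nonnegative and not identically zero there.
\end{proof}

For $\delta>0$ let $F_\delta$ be the set of points of $F$ at distance at least $\delta$ from its relative boundary. If $F$ is a vertex, then $F_\delta=F$. Let
\[
T_\delta=\{\tau\in\rr^r:\ \tau_k\ge\tau_{k+1}+\delta\text{ for }k=0,\dots,r\},\qquad\text{where }\tau_0=1,\ \tau_{r+1}=0 .
\]
Note that $\vol T_\delta\le1/r!$. For a positive integer $L$ define the region
\[
U_L(C,\delta)=\Big\{\xi+\sum_{k=1}^re^{-L\tau_k}v_k:\ \xi\in F_\delta,\ \tau\in T_\delta\Big\}.
\]
For $r=0$ and small $\delta$ this is just $P_\delta$. Let $U_L(\delta)$ be the union of these regions over all chains down to all nonempty faces. It grows as $\delta$ decreases.

\subsection{The weighted number of faces.}

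\begin{theorem}\label{thm:main}
Let $t>0$. Then
\begin{equation}\label{eq:refined}
\sum_{F}\alpha(F)\,\mu(F^\diamond)\,t^{\,d-\dim F}\ \ge\ (1+2t)^d,
\end{equation}
where $F$ runs over the nonempty faces of $P$. Consequently every centrally symmetric $d$-polytope $Q$ satisfies
\[
\sum_{F\ne Q}\mu(F)\,t^{\dim F+1}\ \ge\ (1+2t)^d,
\]
with equality if and only if $Q$ is a linear image of a crosspolytope.
\end{theorem}

\begin{proof}
Put $a=1/(1+2t)$ and $c=ta$, so that $a+2c=1$. For a positive integer $L$ define
\[
\rho_L(u)=a\,\sigma(u)+\frac{c}{L\,(1-|u|+\eta_L)},\qquad \eta_L=\frac1{e^L-1}.
\]
Since $\int_0^1du/(1-u+\eta_L)=L$, this density is admissible. Write
\[
\nu_L(E)=\frac{d!}{2^d}\int_{E\cap\inter P}\vol K_{\rho_L}(x)\,dx\qquad\text{for measurable }E\subseteq\rr^d .
\]
Theorem \ref{thm:density} says that $\nu_L(\rr^d)\ge1$. The following lemma locates this mass.

\begin{lemma}\label{lem:limit}
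The measures $\nu_L$ have the following properties.
\begin{enumerate}[\rm(i)]
\item If $C$ is a chain down to a face $F$ of codimension $r$, then for every $\delta>0$
\[
\limsup_{L\to\infty}\ \nu_L\big(U_L(C,\delta)\big)\le\alpha(F)\,\frac{a^{d-r}c^r}{r!}.
\]
\item $\displaystyle\lim_{\delta\to0}\ \limsup_{L\to\infty}\ \nu_L\big(\rr^d\setminus U_L(\delta)\big)=0$.
\end{enumerate}
\end{lemma}

Assume the lemma for the moment. There are $r!\,\mu(F^\diamond)$ chains down to a face $F$ of codimension $r$. So letting first $L\to\infty$ and then $\delta\to0$ gives
\[
1\le\sum_F\alpha(F)\,\mu(F^\diamond)\,a^{\dim F}c^{\,d-\dim F}.
\]
Dividing by $a^d$ we obtain \eqref{eq:refined}.

For the second statement take $P=Q^\ast$. As $F$ runs over the nonempty faces of $P$, the dual face $F^\diamond$ runs over the faces of $Q$ other than $Q$, and $\dim F^\diamond+1=d-\dim F$. The inequality thus follows from \eqref{eq:refined} and Lemma \ref{lem:alpha}(i). If it is an equality, then $\alpha(F)=1$ for all $F$. By Lemma \ref{lem:alpha}(ii), $P$ is then a linear image of a cube, and $Q$ is a linear image of a crosspolytope. Conversely, the proper faces of a crosspolytope are simplices, and $2^k\binom dk$ of them have dimension $k-1$. So it attains equality.
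\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:limit}]
(i) Put $n=d-r$. We use $(\tau,\xi)\in T_\delta\times F_\delta$ as coordinates on $U_L(C,\delta)$. This is allowed because $K_{\rho_L}(x)$ consists of covectors, so that $\vol K_{\rho_L}(x)\,dx$ has the same form in all coordinates. We compute the limits of the generators $\pm\rho_L(b_ix)\,b_i$ in the frame $d\tau,d\xi$. All estimates below are uniform on $T_\delta\times F_\delta$.

First let $i\notin A(F)$. One of the two slacks $1\pm b_ix$ vanishes on $F$; call it $\ell$. With $k$ and $c_j$ as in Lemma \ref{lem:slack}, we have
\[
\ell(x)=c_ke^{-L\tau_k}\big(1+O(e^{-L\delta})\big),\qquad
d\ell=-L\sum_{j\le k}c_je^{-L\tau_j}\,d\tau_j .
\]
In particular $\ell(x)>0$ for large $L$, and $d\ell/(L\ell)\to-d\tau_k$. Since $\delta\le\tau_k\le1-\delta$, both $L\sqrt{\ell}$ and $\eta_L/\ell$ tend to zero. Therefore
\[
L\ell\,\rho_L(1-\ell)=aL\ell\,\sigma(1-\ell)+\frac{c\,\ell}{\ell+\eta_L}\ \longrightarrow\ c .
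\]
So the pair $\pm\rho_L(b_ix)\,b_i$ tends to $\pm c\,d\tau_k$. Every $k\in\{1,\dots,r\}$ arises in this way, namely from $\ell=\ell_k$.

Next let $i\in A(F)$. Then $|b_i\xi|$ is bounded away from $1$ on $F_\delta$, and $x-\xi\to0$. Hence $\rho_L(b_ix)\to a\,\sigma(b_i\xi)$. The $d\tau$-components of $b_i$ are $O(Le^{-L\delta})$. So the pair $\pm\rho_L(b_ix)\,b_i$ tends to $\pm a\,\sigma(b_i\xi)\,b_i|_F$.

Thus $U_L(C,\delta)\subseteq\inter P$ for large $L$, and $K_{\rho_L}(x)$ converges to the convex hull of two bodies in complementary subspaces. One is the crosspolytope $\conv\{\pm c\,d\tau_k\}$, and the other is $aK_F(\xi)$. This convex hull has volume
\[
\frac{r!\,n!}{d!}\cdot\frac{(2c)^r}{r!}\cdot a^n\vol_nK_F(\xi).
\]
Consequently
\[
\lim_{L\to\infty}\nu_L\big(U_L(C,\delta)\big)=a^nc^r\,\vol T_\delta\cdot\frac{n!}{2^n}\int_{F_\delta}\vol_nK_F(\xi)\,d\xi\ \le\ \alpha(F)\,\frac{a^nc^r}{r!}.
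\]
For $n=0$ the volume $\vol_0K_F$ and the integral are to be read as $1$.

(ii) By \eqref{eq:major}, $\nu_L$ has a density that is at most $\sum_I|\det b_I|\prod_{i\in I}\rho_L(b_ix)$. The term of $I$ is the density of a random point $X_L$ whose coordinates $b_iX_L$, $i\in I$, are independent with density $\rho_L$. It suffices to show, for each basis $I$, that
\begin{equation}\label{eq:prob}
\lim_{\delta\to0}\ \limsup_{L\to\infty}\ \pp\big(X_L\in P\setminus U_L(\delta)\big)=0 .
\end{equation}

We realize all the $X_L$ on one probability space. Independently for each $i\in I$ we make the following choice, which does not depend on $L$. With probability $a$ the index is \emph{central}. It then receives a value $u_i$ with density $\sigma$, and we set $b_iX_L=u_i$. Otherwise it receives one of its two slacks $m$, each with probability $c$, and a uniform \emph{depth} $\tau\in(0,1)$. We then set
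\[
m(X_L)=\frac{e^{-L\tau}-e^{-L}}{1-e^{-L}}=e^{-L\tau}\big(1+o(1)\big).
\]
This quantity has density $1/(L(m+\eta_L))$ on $(0,1)$, so $b_iX_L$ has density $\rho_L$.

We claim that almost surely one of two things happens: either $X_L\notin P$ for all large $L$, or there is a $\delta>0$ with $X_L\in U_L(\delta)$ for all large $L$. The claim shows that the events ``$X_L\in P\setminus U_L(\delta)$ for infinitely many $L$'' decrease to a null set as $\delta\to0$. By Fatou's lemma this implies \eqref{eq:prob}.

To prove the claim, let $m_1,\dots,m_r$ be the slacks that were chosen. Almost surely their depths are distinct, and we order them so that $1>\tau_1>\dots>\tau_r>0$. The points $X_L$ converge to a point $X_\infty$ of the affine space
\[
E=\{m_1=\dots=m_r=0\}.
\]
Given the chosen slacks, $X_\infty$ has a density on $E$. So almost surely every slack that vanishes at $X_\infty$ vanishes on all of $E$.

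If $X_\infty\notin P$, then $X_L\notin P$ for large $L$. Assume now that $X_\infty\in P$. The face $F=P\cap E$ then contains a neighborhood of $X_\infty$ in $E$. Hence $F$ has codimension $r$ and $X_\infty\in\relint F$.

Every slack $\ell$ that vanishes on $F$ can be written uniquely as
\[
\ell=e_1m_1+\dots+e_km_k\qquad\text{with }e_k\ne0 .
\]
We call $k$ its \emph{level} and $e_k$ its \emph{leading coefficient}. Because the depths are strictly decreasing,
\begin{equation}\label{eq:lead}
\ell(X_L)=\big(e_k+o(1)\big)\,e^{-L\tau_k}.
\end{equation}
If some leading coefficient is negative, then again $X_L\notin P$ for large $L$. So assume that all of them are positive, and consider the faces
\[
G_k=P\cap\{m_1=\dots=m_k=0\},\qquad k=0,\dots,r .
\]

We show that $\dim G_k=d-k$. Let $X_L^{(k)}$ be obtained from $X_L$ by changing the coordinates $m_1,\dots,m_k$ to zero and keeping the other coordinates indexed by $I$. The slacks of level at most $k$ vanish identically on $\{m_1=\dots=m_k=0\}$. Those of higher level satisfy \eqref{eq:lead} at $X_L^{(k)}$ too, so they are positive there for large $L$. All remaining slacks are positive at $X_\infty$, and hence at $X_L^{(k)}$ for large $L$. So $G_k$ contains a neighborhood of $X_L^{(k)}$ in $\{m_1=\dots=m_k=0\}$, as required.

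Thus $C=(G_0,\dots,G_r)$ is a chain down to $F$. Let $\ell_1,\dots,\ell_r$ be the slacks fixed for $C$ in Section \ref{sec:coord}. Since $\ell_k$ vanishes on $G_k$ but not on $G_{k-1}$, it has level $k$. By \eqref{eq:lead},
\[
-\tfrac1L\log\ell_k(X_L)\longrightarrow\tau_k\qquad\text{for }k=1,\dots,r .
\]
Moreover, the $\xi$-coordinate of $X_L$ tends to $X_\infty\in\relint F$. So for a sufficiently small $\delta>0$ we have $X_L\in U_L(C,\delta)$ for all large $L$. This proves the claim.
\end{proof}

Let $f_{0,\dots,k-1}(Q)$ be the number of chains of faces $F_0\subset\dots\subset F_{k-1}$ of $Q$ with $\dim F_j=j$. In terms of these flag numbers, Theorem \ref{thm:main} reads
\[
1+\sum_{k=1}^df_{0,\dots,k-1}(Q)\,\frac{t^k}{k!}\ \ge\ (1+2t)^d .
\]
We do not know whether this holds coefficient by coefficient. Two values of $t$ correspond to the two conjectures of the introduction.

\begin{corollary}\label{cor:two}
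Let $Q$ be a centrally symmetric $d$-polytope.
\begin{enumerate}[\rm(i)]
\item $\sum_{F\ne Q}\mu(F)\ge3^d$, with equality only for linear images of crosspolytopes.
\item $\Phi(Q)\ge2^d\,d!$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i) take $t=1$. For (ii) let $t\to\infty$, and note that $f_{0,\dots,d-1}(Q)=\Phi(Q)$.
\end{proof}

Part (ii) is the result of \cite{winter,openai} mentioned in the introduction. For large $t$ the weights in Theorem \ref{thm:main} cannot be dropped, since a $d$-cube with $d\ge3$ has fewer than $2^d$ facets. Dropping them at $t=1$ is exactly the $3^d$-conjecture.

\subsection{Polytopes whose faces have few flags.}

The sum in Theorem \ref{thm:main} has $\s(Q)$ terms. Any upper bound on the weights therefore gives a lower bound on the number of faces.

\begin{corollary}\label{cor:few}
Let $Q$ be a centrally symmetric $d$-polytope, and let $M\ge1$ and $\kappa>0$. If $\mu(F)\le M\kappa^{\dim F+1}$ for all proper faces $F$, then
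\[
\s(Q)\ge\frac1M\Big(1+\frac2\kappa\Big)^d .
\]
In particular, $\s(Q)\ge3^d/\max_{F\ne Q}\mu(F)$.
\end{corollary}

\begin{proof}
Take $t=1/\kappa$ in Theorem \ref{thm:main}. Each term of the sum is then at most $M$.
\end{proof}

So the bound $3^{d-o(d)}$ holds for every family of centrally symmetric polytopes whose proper faces have weight $e^{o(d)}$. We close with two such families. In both, the conjectured bound holds up to a polynomial factor when $c$ is fixed.

\begin{corollary}
Let $Q$ be a centrally symmetric $d$-polytope.
\begin{enumerate}[\rm(i)]
\item If every facet of $Q$ is combinatorially a product of at most $c$ simplices, then $\s(Q)\ge3^d/d^{\,c-1}$.
\item If $Q$ has $2(d+c)$ vertices, then $\s(Q)\ge3^d/\binom{d+c}{c}$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) A nonempty proper face $F$ of dimension $n$ is again such a product. It is simple and has at most $(n+1)^c$ vertices. Hence $\Phi(F)\le n!\,(n+1)^c$ and $\mu(F)\le d^{\,c-1}$.

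(ii) Let $F$ be a nonempty proper face of dimension $n$. It contains at most one vertex from each antipodal pair, and its vertices span a linear space of dimension $n+1$. Representatives of the $d+c$ pairs have a $c$-dimensional space of linear dependencies. So $F$ has at most $n+1+c$ vertices. A complete flag of $F$ is determined by the choice of one vertex in each $F_k\setminus F_{k-1}$. Therefore $\mu(F)\le\binom{n+1+c}{n+1}\le\binom{d+c}{c}$.

In both cases Corollary \ref{cor:few} gives the bound.
\end{proof}

\end{document}
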